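\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\setlist[enumerate]{label=(\alph*)}

\title[Minimizers asymptotic to quadratic cylinders]{Classification of area-minimizing hypersurfaces asymptotic to quadratic cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

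\begin{document}

\begin{abstract}
We classify the entire area-minimizing boundaries that have $C^{p,q}\times\R^k$ as a tangent cone at infinity, where $C^{p,q}$ is a quadratic cone with $p,q\ge6$ and $k$ is arbitrary. Once their axis is fixed, they correspond bijectively to the polynomials of degree at most two on $\R^k$. For fixed $k$, the same holds for all but finitely many pairs $p,q\ge2$. No symmetry, one-sidedness or rate of convergence is assumed. This extends the theorem of Simon and Solomon to cylindrical cones.

The entire graphs among these hypersurfaces correspond to the polynomials without critical points. We classify them whenever $p+q\ge7$, and for $k\ge2$ we obtain continuous families of entire minimal graphs. The proof adapts the leading mode analysis that Bamler and Lai developed for ancient mean curvature flows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

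\subsection{Overview}
When area-minimizing hypersurfaces converge to a cone, their geometry at smaller scales is modeled on entire minimizers that are asymptotic to this cone. It is therefore a basic problem to list these entire minimizers. For a minimizing quadratic cone $C$ this was done by Simon and Solomon \cite{SS}: up to translation, one finds only $C$ and the leaves of the Hardt--Simon foliation \cite{HS}. See \cite{Ma} for non-minimizing cones and \cite{ESp} for the resulting regularity theory.

The next case is that of the cylinders $C\times\R^k$, whose singularities are not isolated. Uniqueness of such tangent cones was studied in \cite{S3,Sz1,FTW}. Sz\'ekelyhidi \cite{Sz2} constructed hypersurfaces with tangent cone $C\times\R$ at a point and described the symmetric ones near that point. For entire hypersurfaces, Simon \cite{S4} and Edelen--Sz\'ekelyhidi \cite{ESz} proved Liouville theorems under the assumption that the hypersurface lies on one side of the cylinder. Without this assumption there are further examples, most notably the entire graphs of Bombieri--De Giorgi--Giusti \cite{BDG} and Simon \cite{S2}. Halavati and Spolaor \cite{HSp} recently constructed an entire example that is asymptotic to a cone with singular link and meets both of its sides. We show that, for most quadratic cones, the complete list is indexed by the polynomials of degree at most two on the axis.

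Our method comes from the classification of ancient cylindrical mean curvature flows by Bamler and Lai \cite{BL1,BL2}. As in their setting, the parameters that distinguish two solutions are much smaller than the distance of either solution from the cylinder. Their idea is to prove a Harnack-type estimate for the \emph{difference} of two solutions. Above a threshold, the difference is dominated by finitely many modes on the cylinder. Cap regions are controlled by models that have already been classified, and regions of unknown geometry contribute only to the threshold. If no mode is present, a sliding argument shows that the solutions agree.

For minimal hypersurfaces the last step presents a new problem. Bamler and Lai slide by time translations, whereas our lowest mode is in general not induced by any symmetry. We construct a foliation that replaces this symmetry. To show that it has no gaps, we prove a two-sided non-collapsing property.

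\subsection{Statement of main results I: Classification of asymptotically cylindrical minimizers}
Fix integers $p,q,k\ge1$ with
\[ m:=p+q+1\ge8,\qquad n:=m+k. \]
We write points of $\R^{n+1}$ as $X=(x,y)$, where $x=(x_1,x_2)\in\R^{p+1}\times\R^{q+1}$ and $y\in\R^k$. Put $r=|x|$, $r_i=|x_i|$ and $G=O(p+1)\times O(q+1)$. A \textbf{minimizer} is an open set $E$ that locally minimizes perimeter, normalized so that it equals its set of points of density one. Its boundary is denoted by $M$, with matching indices. Let
\[ E_\cyl:=\{q r_1^2<p r_2^2\},\qquad M_\cyl=C^{p,q}\times\R^k. \]

\begin{Definition}
$\cA$ is the set of minimizers in $\R^{n+1}$ that have $E_\cyl$ as one of their tangent cones at infinity.
\end{Definition}

Let $\gamma\in(1,2)$ be the smaller root of $\gamma(m-2-\gamma)=m-1$. A polynomial $P$ on $\R^k$ of degree at most two determines the Jacobi field
\[ J_P:=r^{-\gamma}\Big(P(y)-\frac{\triangle P}{2(m-2\gamma)}\,r^2\Big) \]
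on $M_\cyl$. We will see that the tangent cone at infinity of $E\in\cA$ is unique. So far out in each cone $\{r\ge\theta|X|\}$, the boundary $M$ is the graph of a function $u_E$ over $M_\cyl$. We write $o_a$ for a function that is $o(|X|^{a-\gamma})$ in each of these cones.

\begin{Theorem}\label{Thm_main}
Assume that
\begin{equation}\label{eq_dim}
 \min\{p,q\}\ge6\qquad\text{or}\qquad p(p-1)q(q-1)>(n+1)^2.
\end{equation}
Then one can assign to every polynomial $P$ on $\R^k$ of degree at most two a $G$-invariant minimizer $E_P\in\cA$, with $E_0=E_\cyl$, such that the following is true.
\begin{enumerate}
\item Every $E\in\cA$ equals $E_P+(x_0,0)$ for a unique $P$ and a unique $x_0\in\R^{m+1}$.
\item $E_{P\circ g^{-1}}=gE_P$ for every isometry $g$ of $\R^k$.
\item If $P-P'\neq0$ has degree $a$ and top degree part $P''$, then $u_{E_P}-u_{E_{P'}}=J_{P''}+o_a$.
\item For fixed $P$, the hypersurfaces $\partial E_{P+c}$, $c\in\R$, are pairwise disjoint and cover $\R^{n+1}$.
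\end{enumerate}
\end{Theorem}

Constant polynomials give the Hardt--Simon leaves times $\R^k$, and linear ones give the graphs of \cite{BDG,S2} times $\R^{k-1}$. For fixed $k$, condition \eqref{eq_dim} holds for all but finitely many pairs $p,q\ge2$. For $k=1$ it holds whenever $p,q\ge4$.

\subsection{Statement of main results II: Entire minimal graphs}
The next theorem does not require \eqref{eq_dim}. For a symmetric matrix $Q$ we write $J_Q:=J_{y\cdot Qy}$.

\begin{Theorem}\label{Thm_graphs}
For every $E\in\cA$ there are a symmetric $k\times k$ matrix $Q=Q(E)$ and a vector $b=b(E)\in\nul Q$, both invariant under translations of $E$, such that
\begin{equation}\label{eq_Qb}
 u_E=J_Q+o_2,\qquad \partial_zu_E=(b\cdot z)r^{-\gamma}+o_0\quad\text{for all }z\in\nul Q.
\end{equation}
The boundary $M$ is an entire graph if and only if $b\ne0$. Every pair $(Q,b)$ with $0\ne b\in\nul Q$ is realized by exactly one $E\in\cA$ up to translation. This $E$ is $G$-invariant after a translation, and the translations that preserve it are exactly those by $\nul Q\cap b^\perp$.
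\end{Theorem}

So modulo similarities, the entire minimal graphs in $\cA$ that split off no line form a $(k-1)$-parameter family. They are the analogues of the flying wings in \cite{BL2}, while the solutions with $b=0$ are the analogues of the ancient ovals.

We do not settle the case $b=0$ when \eqref{eq_dim} fails. Nor do we treat the minimizing quadratic cones in $\R^8$, whose cylinders carry an additional neutral mode.

\subsection{Structure of the paper and overview of the proof}
Section~\ref{sec_lead} proves the Harnack-type estimate for the difference of two minimizers, assuming that one of them is described at large scales by known models. Section~\ref{sec_asymp} converts it into asymptotics. Our norms are finite a priori, so an absorption argument can take the place of the induction over thresholds in \cite{BL2}. Section~\ref{sec_unique} contains the sliding argument. It also verifies the assumption on the models for all $G$-invariant minimizers, by induction on the degree of $P$.

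Theorem~\ref{Thm_graphs} is proved in Section~\ref{sec_I}. In Section~\ref{sec_II} we add one variable and let $b\to0$, in the spirit of elliptic regularization \cite{I}. The limits of the graphs form the missing foliation, which gives Theorem~\ref{Thm_main}.

\section{Preliminaries}
We identify $\R^k$ with the axis $\{r=0\}$ and write $T_R=\{r<R\}$ for $R\in(0,\infty]$. The constants $C,K,\delta>0$ may change from line to line, and we pass to subsequences without mention. The normal $\nu$ points outward, and balls have positive mean curvature. Every statement about $E$ has a mirror version for the complement of $\ov E$, with $p$ and $q$ interchanged.

We set $\beta:=4$ if $p,q\ge6$ and $\beta:=\frac{m-3}2$ otherwise. Let $\beta':=\beta+\frac14$ and $\kappa:=\beta-\gamma$. Then $\gamma<\beta<\beta'<\frac{m-2}2$. Hence the Jacobi operator $L=\triangle+|A|^2$ of $M_\cyl$ satisfies $Lr^{-\beta'}\le-\delta r^{-\beta'-2}$.

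\subsection{Known results}
We use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item Minimizers are compact in $L^1_{\rm loc}$. Convergence implies local Hausdorff convergence of boundaries, closures and complements, and smooth convergence near regular points of the limit. A continuous graph that bounds a minimizer is smooth \cite{G}.
\item If $E$ is an entire minimizer, then both sides of $M$ and the regular part of $M$ are connected \cite{BG}. With the strict maximum principle \cite{S1}, it follows that two entire minimizers with $M^1\subset\ov{E^0}$ have disjoint or equal boundaries.
\item The cone $C^{p,q}$ is strictly minimizing. So there is a $G$-invariant function $\Lambda(x)$, homogeneous of degree $1+\gamma$, such that $E_\cyl=\{\Lambda<0\}$ and each $\{\Lambda<c\}$ is a minimizer with graph function $cr^{-\gamma}+o_0$. Its boundary is smooth if $c\ne0$. Moreover, $|\nabla\Lambda|\le Cr^\gamma$ and $r^\gamma\dist(\cdot,M_\cyl)\le C|\Lambda|$. See \cite{HS} and \cite[Section 2]{ESz}.
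\item A Jacobi field on $M_\cyl\cap B_s$ that is $O(r^{-\beta'})$ is a sum of homogeneous Jacobi fields, which are $L^2$-orthogonal on every ball about the origin. Each is a sum of products of a homogeneous Jacobi field on $C^{p,q}$ of degree $\ge-\gamma$ and a polynomial in $r^2,y$. See \cite{S4} and \cite[Section 2]{ESz}.
\end{enumerate}
A field of degree $a-\gamma$ is said to have \textbf{weight} $a$. On $C^{p,q}$ the three lowest degrees in (F4) are $-\gamma,0,1$. They belong to $r^{-\gamma}$, translations and rotations \cite{SS}. Since $1<\gamma<2$, the weights below $1+\gamma$ are $0,1,\gamma,2$, and the corresponding fields are
\[ cr^{-\gamma},\qquad (b\cdot y)r^{-\gamma},\qquad x_0\cdot\nu,\qquad J_Q. \]
We denote their span by $\cV$. The fields of weight $1+\gamma$ are exactly those induced by rotations of $\R^{n+1}$.

We call a closed set $Z$ \textbf{weakly minimal} if the following holds: whenever $\Omega$ is a smooth domain and $Z\subset\ov\Omega$ near a point of $Z\cap\partial\Omega$, the mean curvature of $\partial\Omega$ at this point is $\le0$ (compare \cite{W}). Boundaries of minimizers are weakly minimal, and the property is preserved under local Hausdorff limits. If in this situation $\partial\Omega$ is minimal, then $Z$ contains $\partial\Omega$ near the point, by Hopf's barrier argument.

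\subsection{Graphs over the cylinder}
The graph of a function $u$ on $M_\cyl$ is parameterized by $(\cos(u/r)x+r\sin(u/r)\nu,\,y)$, so that $r$ and $y$ are preserved. Fix small constants $c_2\ll c_1$. We say that $u_E$ is defined at $X\in M_\cyl$ if $M\cap B_{c_1r}(X)$ is a graph with scale-invariant $C^3$-norm less than $c_2$. For $y\in\R^k$ let
\[ \omega_E(y,s):=s^{-n-1}\big|(E\triangle E_\cyl)\cap B_s(y)\big|. \]
Suppose that $\omega_E(y,2s)\le\tau^{2n+2}$ for a small $\tau$. By the density estimates, $M$ and $M_\cyl$ are $C\tau^2s$-close in $B_s(y)$. By $\eps$-regularity, $u_E$ is defined on $B_s(y)\cap\{r\ge\tau s\}$, with scale-invariant $C^3$-norm at most $C\tau$.

The \textbf{neck scale} of a minimizer $E$ in $T_R$ is
\[ \sigma_E(y):=\inf\{s>0:\ \omega_E(y,s')\le\eps_0\text{ for all }s'\in[s,R)\}. \]
The small constant $\eps_0$ is fixed in Lemma~\ref{Lem_uniform}. If $0<\sigma_E(y)<R$, then $\omega_E(y,\sigma_E(y))=\eps_0$. Finally, with the center $y$ understood, we set
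\[ \|u\|_s:=s^\gamma\Big(s^{-n}\int_{M_\cyl\cap B_s(y)}u^2\Big)^{1/2}. \]
If $J$ has weight $a$ with respect to this center, then $\|J\|_s=s^a\|J\|_1$.

\section{The leading mode estimate}\label{sec_lead}

\subsection{Terminology and main result}
\begin{Definition}
A \textbf{model} is an entire minimizer $\{w<0\}$ of one of two kinds. Either $w=\Lambda-c$, or $w=f(x)-b\cdot y$, where $b\ne0$, $f$ is smooth and $|\nabla f|\le C(1+r)^\gamma$.

A family of pairs $(E,R)$, with $E$ a minimizer in $T_R$, is \textbf{tame} if every limit of sets $\la_j^{-1}(E_j-y_j)$ with
\[ \la_j\ge\sigma_{E_j}(y_j),\qquad\la_j\to\infty,\qquad R_j/\la_j\to\infty \]
is a model. An entire minimizer is tame if it forms a tame family by itself.
\end{Definition}

For example, each $\{\Lambda<c\}$ is tame. In this section $(E^0,R)$ belongs to a tame family, $\sigma_0:=\sigma_{E^0}$, and constants depend only on the family. Let
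\begin{equation}\label{eq_D}
 d:=\dist(\cdot,M^0),\qquad\rho:=r+d+\sigma_0(y),\qquad D:=d\rho^\beta.
\end{equation}
Let $D^+$ equal $D$ outside $E^0$ and zero on $E^0$. Given a second minimizer $E^1$ in $T_R$, let $u:=u_{E^1}-u_{E^0}$ where both functions are defined, and $u:=0$ elsewhere. Put
\[ N(s):=s^{-\kappa}\sup_{M^1\cap B_s(y)}D. \]

\begin{Proposition}\label{Prop_Harnack}
We always have
\begin{equation}\tag{H1} \|u\|_s\le CN(s). \end{equation}
There is an $\eps>0$ with the following property. If $16s\le R$, $\omega_{E^i}(y,8s)\le\omega\le\eps$ for $i=0,1$, and $\sigma_0\le\eps s$ on $B_s(y)$, then
\begin{equation}\tag{H2} N(s)\le C\|u\|_{2s}+\tfrac1{16}N(2s)+Ks^{-\kappa}. \end{equation}
Moreover, there is a Jacobi field $J=O(r^{-\beta'})$ on $M_\cyl\cap B_{2s}(y)$ with
\begin{equation}\tag{H3} \|u-J\|_{2s}\le\zeta(s)N(8s), \end{equation}
where $\zeta(s)=C\omega^\delta$. If $E^0=E_\cyl$, then we can take $K=0$.
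\end{Proposition}

The term $Ks^{-\kappa}$ is the threshold. It accounts for the part of $M^0$ about which nothing is known, and it is eventually smaller than every mode in $\cV$. For explicit comparison surfaces, related non-concentration estimates were proved with barriers in \cite{Sz1,Sz2,ESz}.

\subsection{Cap regions}
\begin{Lemma}\label{Lem_cap}
There is a $K$ such that if $Z\subset T_R$ is weakly minimal, $X\in Z$ and $K\le\rho(X)\le R/K$, then
\[ D^+(X)\le2^{-\kappa-4}\sup\{D^+(X'):\ X'\in Z,\ |X'-X|<K\rho(X)\}. \]
\end{Lemma}

\begin{proof}
Take counterexamples $E^0_j,Z_j,X_j=(x_j,y_j)$ for $K=j$. Translate by $-y_j$ and rescale so that $\rho_j(X_j)=1$. Then $E_j^0$ converges to a model $E=\{w<0\}$, and $X_j\to X_\infty$. With $\delta_j:=d_j(X_j)>0$, we have
\begin{equation}\label{eq_capbound}
 D_j^+\le2^{\kappa+4}\delta_j\qquad\text{on }Z_j\cap B_{j/2}.
\end{equation}
We record two observations. First, if $E\neq E_\cyl$, then $M\cap\{r\le1\}$ is smooth, and compact modulo the translations that preserve $w$. So for some $c>0$ we have $\omega_E(y,c)>\eps_0$ for all $y$. Hence $\rho_j\ge c$ on any compact set for large $j$. Second, if $\delta_j\to0$, then $X_\infty$ is a regular point of $M$. Indeed, if $r(X_\infty)=0$, then the neck scales at the origin tend to $1$, so $E\ne E_\cyl$.

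\emph{Case 1: $\delta_j\ge c>0$.} The limit $Z$ of the $Z_j$ contains a point with $w>0$, and $d(r+d)^\beta\le C$ on $Z\setminus E$. As $|\nabla w|\le C(1+r)^\gamma$, we get $w\le C(1+r)^{-\kappa}$ on $Z$. So $t:=\sup_Zw\in(0,\infty)$, and $w\le t/2$ on $Z\cap\{r\ge r_0\}$ for some large $r_0$. Replacing $Z$ by a limit of translates, we may assume that the supremum is attained.

If it is attained at a regular point of $\{w=t\}$, then $Z$ contains this level set, which is a contradiction. Otherwise $\{w=t\}=M_\cyl$, and the point lies on the axis. In this case we maximize $w(x-x_0)$ over $Z\cap\{r\le r_0\}$, where $x_0$ is small and $\Lambda(-x_0)>0$. The supremum exceeds $t$, so its level set is smooth, and we reach the same contradiction at $r=r_0$.

\emph{Case 2: $\delta_j\to0$.} We linearize in the viscosity sense, as in \cite{Sa}. For a regular point $X\in M$, let $\ov u(X)$ be the largest limit of $\dist(X'_j,E^0_j)/\delta_j$ along subsequences of points $X_j'\in Z_j$ tending to $X$. Put $\ov u(X)=0$ if there are no such points. Then $\ov u\ge0$ is upper semicontinuous and $\ov u(X_\infty)\ge1$. By \eqref{eq_capbound} we have $\ov u\le Cr^{-\beta}$, and $\ov u$ is bounded if $E\ne E_\cyl$.

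Suppose that a smooth function $\varphi$ touches $\ov u$ strictly from above at a point where $\ov u>0$. Then, for suitable constants $t_j\to0$, the normal graph of $\delta_j(\varphi+t_j)$ over $M^0_j$ touches $Z_j$ from the outside. Its mean curvature is $-\delta_j(L\varphi+o(1))$, so $L\varphi\ge0$. Thus $\ov u$ is a viscosity subsolution.

If $E\ne E_\cyl$, let $v:=1/|\nabla w|\ge c(1+r)^{-\gamma}$, which is a Jacobi field. If $E=E_\cyl$, let $v:=r^{-\gamma}+r^{-\beta'}$, which is a supersolution. In both cases $\ov u/v$ is arbitrarily small outside subsets of the regular part that are compact modulo translations. After passing to an upper limit of translates, it attains a positive maximum. By the strong maximum principle it is constant, which is a contradiction.
\end{proof}

\begin{Corollary}\label{Cor_onesided}
Suppose that $R=\infty$ and $\omega_{E^0}(0,s)\to0$ as $s\to\infty$. Let $Z$ be weakly minimal, and assume that $(Z\setminus\ov{E^0})\cap\{r\ge\theta|X|\}$ is bounded for every $\theta>0$. Then $D^+\le K$ on $Z$.
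\end{Corollary}

\begin{proof}
We have $\rho=o(s)$ on $(Z\setminus\ov{E^0})\cap B_s$. So for large $s$, Lemma~\ref{Lem_cap} gives
\[ \sup_{Z\cap B_s}D^+\le2^{-\kappa-4}\sup_{Z\cap B_{2s}}D^++K. \]
Now iterate, using $D^+=O(s^{1+\beta})$ and $1+\beta<\kappa+4$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_Harnack}}
Where both graph functions are defined, $|u|$ is comparable to $d$. So $|u|\le Cs^\kappa N(s)r^{-\beta}$ on $B_s(y)$, which gives (H1).

For (H2), let $X\in M^1\cap B_s(y)$. If $\rho\le K$, then $D\le K^{1+\beta}$. If $K\le\rho\le s/K$, then Lemma~\ref{Lem_cap} or its mirror version gives $s^{-\kappa}D\le\frac1{16}N(2s)$. If $\rho\ge s/K$ and $\eps$ is small, then $r\ge s/(2K)$. In this region $u$ solves a linear elliptic equation, and interior estimates give $s^{-\kappa}D\le C\|u\|_{2s}$. If $E^0=E_\cyl$, we remove $K$ by applying (H2) to large dilations of $E^1$.

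For (H3), rescale so that $s=1$ and let $\tau^{2n+2}=\omega$. On $\{r\ge\tau\}\cap B_4(y)$, the equation for $u$ differs from $Lu=0$ by terms with scale-invariant coefficients of size $C\tau$. Let $\chi(r)$ be a cutoff function that vanishes for $r\le2\tau$ and equals $1$ for $r\ge3\tau$. By Schauder estimates, on $B_3(y)$,
\[ |L(\chi u)|\le CN(8)\big(\tau+1_{\{r\le3\tau\}}\big)r^{-\beta-2}\le CN(8)\tau^{1/4}r^{-\beta'-2}. \]
Solve $Lz=L(\chi u)$ with zero boundary values on domains that exhaust the regular part of $M_\cyl\cap B_3(y)$. The barrier $r^{-\beta'}$ gives a limit with $|z|\le CN(8)\tau^{1/4}r^{-\beta'}$. Then $J:=\chi u-z$ satisfies (H3). \qed

\section{Asymptotics of the difference of two minimizers}\label{sec_asymp}

\subsection{Mode analysis}
In this subsection $u$ and $N$ are any functions that satisfy (H1)--(H3), with $s^\kappa N(s)$ finite and non-decreasing. Let $U_s=\sum_aU_s^a$ be the $L^2(M_\cyl\cap B_s(y))$-projection of $u$ to $\cV$, decomposed by weight.

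\begin{Proposition}\label{Prop_modes}
Suppose that (H1)--(H3) hold for $s\in[s_0,S]$. For $a\in[0,1+\gamma)$ put
\[ \mathsf A:=s_0^{-a}N(2s_0)+S^{-a}N(8S)+Ks_0^{-\kappa-a}. \]
The following holds for $s\in[s_0,S]$, with constants $\eps,C,\delta'>0$ independent of $s_0$ and $S$.
\begin{enumerate}
\item If $a$ is not a weight and $\zeta\le\eps$, then $N(s)\le C\mathsf As^a$.
\item If $a$ is a weight and $\zeta(s)\le\eps(s_0/s)^\delta$, then $N(s)\le C\mathsf As^a$ and
\[ \|u-U_S^a\|_s\le C\mathsf As^a\big((s_0/s)^{\delta'}+(s/S)^{\delta'}\big). \]
If $a=0$, then the first term of $\mathsf A$ may be omitted.
\end{enumerate}
\end{Proposition}

\begin{proof}
By (F4), the projection of a Jacobi field to $\cV$ does not depend on $s$, and the remainder has weights $\ge1+\gamma$. So (H3) implies, for each weight $a'<1+\gamma$,
\begin{equation}\label{eq_ODI}
\begin{aligned}
 \|U^{a'}_s-U^{a'}_{2s}\|_s&\le C\zeta(s)N(8s),\\
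 \|u-U_s\|_s&\le2^{-1-\gamma}\|u-U_{2s}\|_{2s}+C\zeta(s)N(8s).
\end{aligned}
\end{equation}
It suffices to consider the scales $s=2^{-i}S\in[s_0,S]$. Let $\mathsf N$ be the maximum of $s^{-a}N(s)$ over these scales. The error terms in \eqref{eq_ODI} are at most $C\zeta(s)(\mathsf A+\mathsf N)s^a$.

We sum \eqref{eq_ODI} downward from $S$ for the remainder and for $a'\ge a$, and upward from the smallest scale for $a'<a$. The initial terms are bounded by (H1). If $a=0$, there are no upward sums. All sums are geometric, and we obtain $\|u\|_s\le C(\mathsf A+\eps\mathsf N)s^a$. In case (b) we also obtain the asserted bound on $u-U_S^a$, with $\mathsf A+\eps\mathsf N$ in place of $\mathsf A$. Since $2^a/16\le\frac12$, (H2) now gives $\mathsf N\le C\mathsf A+(C\eps+\frac12)\mathsf N$. So $\mathsf N\le C\mathsf A$ for small $\eps$.
\end{proof}

\begin{Corollary}\label{Cor_leading}
Suppose that (H1)--(H3) hold for all large $s$, with $\zeta=O(s^{-\delta})$ and $N=O(s^a)$ for some $a<1+\gamma$. Then either $N=O(s^{-\kappa})$, or there is a homogeneous $J\in\cV\setminus\{0\}$ such that
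\[ \|u-J\|_s=o(\|J\|_s)\quad\text{and}\quad N(s)\le C\|J\|_s\quad\text{for large }s. \]
\end{Corollary}

We call $J$ the \textbf{leading mode}. In the first case we say that the leading mode vanishes.

\begin{proof}
We may assume that $\delta$ is smaller than the gaps between the weights in $\cV$. Choose $a'\in[a-\delta,a-\delta/2]$ that is not a weight. The errors in \eqref{eq_ODI} are $O(s^{a'})$. So the remainder and the components of weight $<a'$ are $O(s^{a'})$. The components of weight $>a'$ converge, with error $O(s^{a'})$, and their limits vanish for weights $>a$. Hence $\|u-J\|_s=O(s^{a'})$, where $J$ is zero or homogeneous with weight in $(a',a]$. Iterating (H2) gives $N(s)\le C\|J\|_s+O(s^{a'}+s^{-\kappa})$. If $J\ne0$ or $a'\le-\kappa$, we are done. Otherwise we repeat the argument with $a'$ in place of $a$.
\end{proof}

\subsection{Convergence to the cylinder}
The next lemma is a version at infinity of the uniqueness theorem in \cite{S3}.

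\begin{Lemma}\label{Lem_rate}
If $E\in\cA$, then $\omega_E(0,s)=O(s^{-\delta})$.
\end{Lemma}

\begin{proof}
For an entire minimizer $E$ and a rotation $g$, let $e_g(s)=s^{-1-\gamma}N(s)$, taken for the pair $(E_\cyl,gE)$. Let $e(s)$ and $\hat\omega(s)$ be the infima of $e_g(s)$ and $\omega_{gE}(0,s)$ over $g$. By \eqref{eq_D} we have $e_g\le C(e_{g'}+|g-g'|)$. When $\hat\omega$ is small, comparing the graphs on $\{r\ge s/10\}$ shows that almost optimal rotations at the scales $s$ and $2s$ differ by at most $C(e(s)+e(2s))$, modulo symmetries of $M_\cyl$.

We claim that for suitable $\ell$ and $\eps$,
\begin{equation}\label{eq_three}
 \hat\omega(8\ell s)\le\eps\quad\Longrightarrow\quad e(s)\le\tfrac12\sup_{[s/\ell,\ell s]}e.
\end{equation}
Fix a large $\ell$ and consider counterexamples with $s=1$ and $\hat\omega(8\ell)\to0$. Let $\eps_j\to0$ be the suprema on the right. After a rotation, $N(s)\le C\eps_j(\log\ell)s^{1+\gamma}$ on $[1/\ell,\ell]$. So $u/\eps_j$ converges in $L^2(B_{\ell/2})$ to a Jacobi field $J=O(r^{-\beta})$. Let $J'$ be its part of weight $1+\gamma$. By orthogonality,
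\[ \|J-J'\|_s\le C(\log\ell)s^{1+\gamma}\big((\ell s)^{-\delta}+(s/\ell)^\delta\big). \]
A further rotation of size $C\eps_j\log\ell$ replaces $J$ by $J-J'$ and preserves the form of the bound on $N$. Iterating (H2) with $K=0$, from scale $1$ to scale $\ell/8$, gives $N(1)\le C\eps_j\ell^{-\delta}\log\ell$ for large $j$. This is a contradiction if $\ell$ is large.

By \eqref{eq_three}, every minimizing cone with $\hat\omega\le\eps$ is a rotation of $E_\cyl$. The set of tangent cones at infinity is connected, so $\hat\omega(s)\to0$ for $E\in\cA$. Now \eqref{eq_three} gives $e(s)=O(s^{-\delta})$. Hence the optimal cylinders converge at a polynomial rate, and their limit must be $E_\cyl$.
\end{proof}

So Corollary~\ref{Cor_leading} applies to any pair $E^0,E^1\in\cA$ in which $E^0$ is tame. If the leading mode $J$ has weight $a$, then $u=J+o_a$. By interior estimates, this expansion may be differentiated. If the leading mode vanishes, then $D$ is bounded on $M^1$. Taking $E^0=E_\cyl$, we obtain the matrix $Q(E)$ in \eqref{eq_Qb}. Directly from the definition of the graph function,
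\begin{equation}\label{eq_transl}
\begin{aligned}
 u_{E+(x_0,0)}-u_E&=x_0\cdot\nu+o_\gamma,\\
 u_{E+z}-u_E&=-2(Qz\cdot y)r^{-\gamma}+o_1\qquad(z\in\R^k).
\end{aligned}
\end{equation}

\subsection{Uniform estimates}
Fix a constant $K_0$, on which all further constants may depend. We call $(E,R)$ \textbf{admissible} in two cases. Either $R=\infty$, $E\in\cA$ and $|Q(E)|\le K_0$. Or $R$ is finite and large, $E$ is a minimizer in $T_R$, and
\[ \{\Lambda<-K_0R^2\}\subset E\subset\{\Lambda<K_0R^2\}\quad\text{in }T_R. \]
In the second case $\sup\sigma_E=o(R)$ as $R\to\infty$.

\begin{Lemma}\label{Lem_uniform}
Let $(E,R)$ be admissible, $y\in\R^k$ and $\max\{\sigma_E(y),1\}\le\la\le s\le R/100$.
\begin{enumerate}
\item We have $\omega_E(y,s)\le C(\la/s)^\delta$, and $\sigma_E\le C(\la/s)^\delta s$ on $B_s(y)$.
\item For $a=2$ there is a field $J$ of weight $a$ with $\|J\|_1\le C$ and
\[ \|u_E-J\|_s\le C\la^{1+\gamma}(s/\la)^a\big((\la/s)^\delta+(s/R)^\delta\big). \]
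Here $J=J_{Q(E)}$ if $R=\infty$, and $J=U^2_{R/100}$ otherwise. If $R=\infty$ and $u_E$ has a leading mode $J$ of weight $1$, then the same bound holds for $a=1$, with $C$ depending on $E$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider the pair $(E_\cyl,E)$. We always have $N(s)\le Cs^{1+\gamma}$. Moreover, $N(8S)\le CS^2$. This holds for $S=R/100$ by (F3) if $R<\infty$, and for all large $S$ by Corollary~\ref{Cor_leading} if $R=\infty$.

Fix an exponent in $(2,1+\gamma)$, and choose $\eps_0$ so small that Proposition~\ref{Prop_Harnack} and Proposition~\ref{Prop_modes}(a) apply on $[\la,S]$ with this exponent. This is not circular, as $\sigma_{E_\cyl}\equiv0$. We get $N(s)\le C(\la/s)^\delta s^{1+\gamma}$. So $M\cap B_s(y)$ lies within $C(\la/s)^\delta s$ of $M_\cyl$. Together with $\omega_E\le\eps_0$, this gives the first bound in (a). The second follows by comparing balls with different centers. Now Proposition~\ref{Prop_modes}(b) applies with $s_0=C\la$ and gives (b). If $R=\infty$, we let $S\to\infty$.
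\end{proof}

Bounds like (b) pass to limits on the regions where the graphs converge smoothly, and this suffices to identify leading modes. We therefore obtain:

\begin{Corollary}\label{Cor_limit}
Let $(E_j,R_j)$ be admissible, $\la_j\ge\max\{\sigma_{E_j}(y_j),1\}$ and $R_j/\la_j\to\infty$. Then every limit $E$ of $\la_j^{-1}(E_j-y_j)$ lies in $\cA$. With $J_j$ and $a$ as in Lemma~\ref{Lem_uniform}(b), it satisfies $u_E=\lim\la_j^{a-1-\gamma}J_j+o_a$.
\end{Corollary}

\section{Uniqueness}\label{sec_unique}

\subsection{Separation}
Let $E^0$ belong to a tame family of admissible entire minimizers. Let $E^1\in\cA$ satisfy $u=cr^{-\gamma}+o_0$ for some $c\in\R$, and write $\sigma_i=\sigma_{E^i}$. Suppose that $\la\ge\max\{1,\sigma_0(y),\sigma_1(y)\}$. By Lemma~\ref{Lem_uniform}(a), we can apply Proposition~\ref{Prop_modes}(b) with $a=0$, $s_0=C\la$ and $S\to\infty$. This gives, for $s\ge\la$,
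\begin{equation}\label{eq_const}
 N(s)+(s/\la)^\delta\|u-cr^{-\gamma}\|_s\le C\big(|c|+\la^{-\kappa}\big).
\end{equation}

\begin{Lemma}\label{Lem_sep}
There is a $K$, depending only on the family, such that:
\begin{enumerate}
\item $\sigma_1\le K\big(1+\sigma_0+|c|^{1/(1+\gamma)}\big)$.
\item Let $c>0$, $X\notin E^1$ and $\la:=r+\sigma_0(y)+c^{1/(1+\gamma)}$. If $c\la^\kappa\ge K$, then $\dist(X,E^0)\ge c\la^{-\gamma}/K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Take counterexamples at points $y_j$ and rescale by $\sigma_1(y_j)$. Then $E^0_j\to E_\cyl$ by Lemma~\ref{Lem_uniform}(a). Hence $E^1_j\to E_\cyl$ by \eqref{eq_const} and Corollary~\ref{Cor_limit}. This contradicts $\omega_{E_j^1}(0,1)=\eps_0$.

(b) Take counterexamples for $K=j$. Since $c\la^\kappa\le\la^{1+\beta}$, we have $\la_j\to\infty$. Translate by $-y_j$ and rescale by $\la_j$. The coefficient becomes $\tilde c_j=c_j\la_j^{-1-\gamma}\le1$, and the threshold becomes $\la_j^{-1-\beta}=o(\tilde c_j)$. By (a) and \eqref{eq_const},
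\begin{equation}\label{eq_const2}
 N(s)+s^\delta\|u-\tilde c_jr^{-\gamma}\|_s\le C\tilde c_j\qquad\text{for }s\ge1.
\end{equation}
The mirror version of Corollary~\ref{Cor_onesided} gives $D=o(\tilde c_j)$ on $M^1_j\cap E^0_j$. Also $\dist(X_j,E^0_j)=o(\tilde c_j)$. The limits $E^0_\infty,E^1_\infty$ lie in $\cA$, the first is a model, and $X_\infty\in\ov{E^0_\infty}\setminus E^1_\infty$.

Suppose that $\tilde c_j$ stays away from zero. Then $M^1_\infty$ misses $E^0_\infty$, and it differs from $M^0_\infty$ by \eqref{eq_const2}. So $\ov{E^0_\infty}\subset E^1_\infty$ by (F2), which is a contradiction.

Suppose that $\tilde c_j\to0$. Then $E^1_\infty=E^0_\infty$. As in the proof of Lemma~\ref{Lem_cap}, $X_\infty$ is a regular point, and $\rho_j$ is locally bounded from below on the regular part. So the height of $M^1_j$ over $M_j^0$, divided by $\tilde c_j$, converges there to a Jacobi field. This field is non-negative. It is not identically zero by \eqref{eq_const2}, so it is positive. But it vanishes at $X_\infty$.
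\end{proof}

\subsection{Sliding}
\begin{Definition}
A \textbf{sliding family} consists of tame minimizers $F_c\in\cA$, $c\in\R$, with two properties. First, $u_{F_c}-u_{F_0}=cr^{-\gamma}+o_0$. Second, for each $s$, the maps $c\mapsto(F_c-y)\cap B_s\in L^1$ with $\sigma_{F_0}(y)\le s$ are equicontinuous.
\end{Definition}

By Lemma~\ref{Lem_sep}(a), this notion is invariant under shifts of the parameter.

\begin{Lemma}\label{Lem_slide}
Let $(F_c)$ be a sliding family and $E^0=F_0$. Let $Z$ be a weakly minimal set on which $D^+$ is bounded. Assume that $Z$ is the boundary of an entire minimizer, or that all limits of $F_c-y_j$ with $\sigma_0(y_j)$ bounded have smooth boundary. Then $Z\subset\ov{F_0}$.
\end{Lemma}

\begin{proof}
Let $c>0$ and $X\in Z\setminus F_c$, and define $\la$ as in Lemma~\ref{Lem_sep}(b). If $c\la^\kappa\ge K$, then $d\ge c\la^{-\gamma}/K$. This implies $\rho\ge\la/C$ and $D^+\ge c\la^\kappa/C$. So in any case $c\la^\kappa\le C$.

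It suffices to show that $Z\subset F_c$ for all $c>0$. Otherwise the supremum $c_*$ of the values for which this fails is positive and finite, and $Z\subset\ov{F_{c_*}}$. Choose $c_j\to c_*$ and $X_j\in Z\setminus F_{c_j}$. Then $r(X_j)$ and $\sigma_0(y_j)$ are bounded. After translation by $-y_j$, the sets $F_{c_j}$ and $F_{c_*}$ have the same limit $F$. The limit $Z_\infty$ of $Z-y_j$ lies in $\ov F$ and meets $\partial F$.

By (F2) or Hopf's argument, $\partial F\subset Z_\infty$. Consider the distance from the limit of $F_0-y_j$. On $Z_\infty$ it is at most $Cr^{-\beta}$. At points of $\partial F$ with $y=0$ and $r$ large, it is at least $c_*r^{-\gamma}/C$ by Lemma~\ref{Lem_sep}(b). This is a contradiction.
\end{proof}

\begin{Proposition}\label{Prop_unique}
Let $(F_c)$ be a sliding family.
\begin{enumerate}
\item If $E\in\cA$ and $u_E-u_{F_0}=cr^{-\gamma}+o_0$, then $E=F_c$.
\item The sets $F_c$ increase with $c$. Their boundaries are pairwise disjoint and cover $\R^{n+1}$.
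\end{enumerate}
In particular, suppose that $F\in\cA$ is tame and that for some $z\in\R^k$
\begin{equation}\label{eq_graphcrit}
 u_{F-cz}-u_F=cr^{-\gamma}+o_0\qquad\text{for all }c.
\end{equation}
Then $(F-cz)$ is a sliding family, and $\partial F$ is a smooth entire graph in the direction $z$.
\end{Proposition}

\begin{proof}
(a) The leading mode of the pair $(F_c,E)$ vanishes, so $D$ is bounded on $M$. Lemma~\ref{Lem_slide} and its mirror version give $M\subset\partial F_c$. Hence $E=F_c$.

(b) For $c'<c$, Corollary~\ref{Cor_onesided} and Lemma~\ref{Lem_slide} give $\partial F_{c'}\subset\ov{F_c}$. So $\ov{F_{c'}}\subset F_c$ by (F2). By Lemma~\ref{Lem_sep}(b) and its mirror version, a given point lies in $F_c$ for $c\gg0$ and outside $F_c$ for $c\ll0$. By continuity it lies on some $\partial F_c$.

The last statement follows from the area bounds for minimizers, (b) and (F1).
\end{proof}

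\subsection{Invariant minimizers are tame}
\begin{Proposition}\label{Prop_tame}
The $G$-invariant admissible pairs form a tame family.
\end{Proposition}

\begin{proof}
By Corollary~\ref{Cor_limit} and $\gamma>1$, the relevant limits $E$ are $G$-invariant, lie in $\cA$ and have $Q(E)=0$. We show that any such $E$ is a model. The leading mode of $u_E$ is $G$-invariant, so it does not have weight $\gamma$. If it vanishes or has weight $0$, then $E=\{\Lambda<c\}$, by Proposition~\ref{Prop_unique}(a) for the Hardt--Simon family.

Now suppose that it is $(b\cdot y)r^{-\gamma}$ with $b\ne0$. By Corollary~\ref{Cor_limit} with $a=1$, all large-scale limits of $E$ fall under the previous case. So $E$ is tame, and \eqref{eq_graphcrit} holds for $z=b/|b|^2$. By Proposition~\ref{Prop_unique}, $M$ is a smooth entire graph that is invariant under translations in $\R^k$ perpendicular to $b$. Thus $E=\{w<0\}$ with $w=f(x)-b\cdot y$.

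It remains to bound $\nabla f$. Let $X\in M$ with $r$ large. Then $\sigma_E(y')\le Cr$ for $|y'-y|\le|z|$. Otherwise, rescaling by the neck scale would produce a limit $\{\Lambda<c\}$ with $c\neq0$ whose boundary meets the axis. So Lemma~\ref{Lem_sep}(b) gives $\dist(X-z,E)\ge r^{-\gamma}/C$.

By tameness, $M\cap B_{r/C}(X)$ is a single sheet with curvature at most $C/r$. The Harnack inequality for the positive Jacobi field $|\nu\cdot z|=1/|\nabla w|$ on this sheet gives $\dist(X-z,E)\le C/|\nabla w(X)|$. Hence $|\nabla f|\le Cr^\gamma$.
\end{proof}

\section{Proofs of the main results I: Entire graphs}\label{sec_I}

\subsection{Existence}
We call $E\in\cA$ \textbf{centered} if it is invariant under $G$ and under the reflection of $\R^k$ in $\nul Q(E)$.

\begin{Proposition}\label{Prop_exist}
For every symmetric $Q$ and $b\in\nul Q$ there is a centered $E\in\cA$ that satisfies \eqref{eq_Qb} and is invariant under translations by $\nul Q\cap b^\perp$. Moreover, $\sigma_E(0)$ is bounded in terms of $Q$ and an upper bound for $|b|$.
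\end{Proposition}

\begin{proof}
We may assume that $Q$ is diagonal with entries $q_i$, and that $b=b_ke_k$. Let $I$ be the regular solution of $I''+\frac{m-1-2\gamma}rI'=I$ with $I(0)=1$. Put
\[ h_R:=\sum_{i=1}^k2q_iR^2\Big(1-I\Big(\frac rR\Big)\cos\frac{y_i}R\Big)+b_kR\,I\Big(\frac rR\Big)\sin\frac{y_k}R. \]
Then $r^{-\gamma}h_R$ is a Jacobi field whose part of weight $2$ is $J_Q$. For $|c|\le C_0R^2$, let $\Gamma_c$ be the graph of $R^{-\gamma}(h_R+c)$ over $M_\cyl\cap\{r=R\}$. We choose $C_0$ so that $|h_R|<C_0R^2$ on $\{r=R\}$.

\emph{Step 1: Plateau problems.} We minimize perimeter in $T_R/2\pi R\mathbb Z^k$ among sets whose trace is the side of $\Gamma_c$ containing $\{x_1=0\}$. The wall is mean convex, so the solutions meet it only in $\Gamma_c$. Unions of solutions are solutions, so there is a largest one, $F_c$, and it has all symmetries of the data. The same is true on every finite cover. Hence the lift of $F_c$ is a minimizer in $T_R$; compare \cite{CL}. Comparison with the level sets of $\Lambda$ shows that $(F_c,R)$ is admissible, that $0\in\ov{F_c}$ for $c=C_0R^2$, and that $0\notin F_c$ for $c=-C_0R^2$.

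Some value of $c$ lies in the closures of both $\{c:0\in\ov{F_c}\}$ and $\{c:0\notin F_c\}$. Taking limits, we obtain two symmetric solutions $E^\pm$ with the same boundary data, such that $0\in\ov{E^+}$ and $0\notin E^-$. They belong to a tame family by Proposition~\ref{Prop_tame}.

From now on $R\to\infty$ along an arbitrary sequence, and $b_k$ may vary in a bounded set. By Allard's interior and boundary regularity theorems \cite{Al}, $R^{-1}M^\pm$ converges smoothly to $M_\cyl$ on $\{0<r\le1\}$. A periodic Jacobi field on this set that is $O(r^{-\beta})$ is determined by its boundary values, by comparison with small multiples of $r^{-\beta'}$. So $R^{\gamma-2}(u_{E^-}-r^{-\gamma}(h_R+c))(R\,\cdot)\to0$ in $L^2_{\rm loc}$. In particular, the field $J$ of Lemma~\ref{Lem_uniform}(b), taken at the origin, tends to $J_Q$.

\emph{Step 2: Differences.} Let $E^0=E^-$. Either let $E^1=E^+$ and $t=0$, or, if $b\ne0$, let $E^1=E^--te_k$ with $1\le t=o(R)$. We claim that
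\begin{equation}\label{eq_global}
 D\le C(1+tR^\kappa)\qquad\text{on }M^1.
\end{equation}
Otherwise $\sup D/(1+tR^\kappa)\to\infty$. At a point where $D\ge\frac12\sup D$, Lemma~\ref{Lem_cap} forces $\rho\ge R/K$, hence $r\ge R/(2K)$. The boundary data differ by $O(tR^{-\gamma})$, with all scale-invariant derivatives. So $R^\beta u(R\,\cdot)/\sup D$ converges to a non-zero periodic Jacobi field that is $O(r^{-\beta})$ and has zero boundary values. This is impossible.

If $t\ge1$, then \eqref{eq_global} and the same uniqueness statement show that $t^{-1}R^\gamma u(R\,\cdot)-b_kr^{-\gamma}I(r)\cos y_k\to0$. Proposition~\ref{Prop_modes}(b) with $a=0$ now gives, for $\la':=\sigma_{E^-}(0)+t\le s\le R/100$,
\begin{equation}\label{eq_bfinite}
 N(s)\le Ct,\qquad\|u-tb_kr^{-\gamma}\|_s\le Ct\big((\la'/s)^\delta+(s/R)^\delta+o(1)\big).
\end{equation}

\emph{Step 3: The limit.} We claim that $\la:=\max_\pm\sigma_{E^\pm}(0)$ is bounded. If not, then by \eqref{eq_global} the sets $\la^{-1}E^\pm$ converge to the same model. This model is not $E_\cyl$, and its boundary contains the origin. So it has the form $\{f(x)<b'\cdot y\}$ with $b'\ne0$. The reflection symmetries force $b\ne0$ and $b'\parallel e_k$. But \eqref{eq_bfinite} with $t=\la$ shows that the model is invariant under translation by $e_k$. This is a contradiction.

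So by Corollary~\ref{Cor_limit}, for fixed $b$ the sets $E^-$ converge to some $E\in\cA$ with $Q(E)=Q$. It has the required symmetries and the required bound on the neck scale. If $b\ne0$, then \eqref{eq_bfinite} with $t=1$ gives $u_{E-e_k}-u_E=b_kr^{-\gamma}+o_0$. Since $q_k=0$, we have $\partial_k^2u_E=o_0$, and \eqref{eq_Qb} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_graphs}}
Let $E\in\cA$ and $Q=Q(E)$. Let $E^Q$ be the solution from Proposition~\ref{Prop_exist} for $(Q,0)$. It is tame, and the leading mode of $(E^Q,E)$ vanishes or has weight less than $2$. By \eqref{eq_transl}, a translation in $x$ removes a mode of weight $\gamma$. After a further translation in the range of $Q$, we have
\begin{equation}\label{eq_normal}
 u_E-u_{E^Q}=(b\cdot y)r^{-\gamma}+o_1\qquad\text{for some }b\in\nul Q.
\end{equation}
If $E$ is centered, then no translation is needed. Differentiating \eqref{eq_normal} gives \eqref{eq_Qb}. The second identity in \eqref{eq_Qb} is equivalent to $\nu\cdot z=-(b\cdot z)r^{-\gamma}+o_0$ on $M$, so it is invariant under translations.

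Suppose that $b\ne0$, and let $W$ be the solution from Proposition~\ref{Prop_exist} for $(Q,b)$. It also satisfies \eqref{eq_normal}, so $u_E-u_W=cr^{-\gamma}+o_0$ for some $c$. By Proposition~\ref{Prop_unique}, $\partial W$ is a smooth entire graph and $E$ is a translate of $W$. By \eqref{eq_transl} and \eqref{eq_Qb}, a translation that preserves $W$ lies in $\nul Q\cap b^\perp$.

Suppose that $b=0$. Then $u_E-u_{E^Q}=cr^{-\gamma}+o_0$, so $\sigma_E$ is bounded on $\nul Q$ by Lemma~\ref{Lem_sep}(a). Hence $\nul Q$ lies within a bounded distance of $M$. If $M$ were an entire graph in a direction $e$, then $\nu\cdot e$ would have a sign. Passing to the tangent cone gives $e\in\R^k$. Then $\partial_eJ_Q$ has a sign, so $e\in\nul Q$. But for an entire graph, $\dist(te,M)\to\infty$ as $t\to\infty$. So $M$ is not an entire graph. \qed

\section{Proofs of the main results II: The full classification}\label{sec_II}

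\subsection{Non-collapsing}
The next result is an analogue of non-collapsing for mean convex flows \cite{An}. Its proof adapts the convex envelope method of Alvarez--Lasry--Lions \cite{ALL}.

\begin{Proposition}\label{Prop_balls}
Let $W\in\cA$ be $G$-invariant with $b(W)\ne0$. Then $W$ is a union of open balls centered on $\{x_1=0\}$, and the complement of $\ov W$ is a union of open balls centered on $\{x_2=0\}$.
\end{Proposition}

\begin{proof}
By symmetry it suffices to prove the first statement. Let $\Pi=\{x_1=0\}$, and let $Y$ denote the projection of $X$ to $\Pi$. Let $W'$ be the union of all open balls in $W$ that are centered on $\Pi$. Since $E_\cyl$ contains no half-space, a ball in $W$ whose closure contains $X$ has radius at most $C(1+|X|)$.

We use one elementary observation. Suppose that $X\in W'$, $X_i\notin W$, and $Y=\sum\theta_iY_i$ is a convex combination. Then
\begin{equation}\label{eq_hull}
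 |X|^2<\textstyle\sum\theta_i|X_i|^2.
\end{equation}
Indeed, if $Y_*$ is the center of a ball as above that contains $X$, then $|X|^2-2Y\cdot Y_*<|X_i|^2-2Y_i\cdot Y_*$ for each $i$.

\begin{Claim}
The set $Z:=\R^{n+1}\setminus W'$ is weakly minimal.
\end{Claim}

\begin{proof}
Let $\Omega$ be a smooth domain with $\Omega\subset W'$ near a point $X_0\in\partial\Omega\cap Z$. We must show that its mean curvature at $X_0$ is non-negative. This is clear if $X_0\in\partial W$, so let $X_0\in W$. Taking a limit of balls, we find a ball $B\subset W$ centered on $\Pi$ with $X_0\in\partial B$. After a translation along $\Pi$, we have $B=B_\varrho(0)$.

The point $Y_0$ lies in the convex hull of the projection of $\partial B\cap\partial W$. Otherwise we could move the center slightly in a separating direction and obtain a ball in $W$ that contains $X_0$. So there are $X_1,\dots,X_l\in\partial B\cap\partial W$ with affinely independent projections, such that $Y_0=\sum\theta_iY_i$ with $\theta_i>0$ and $\sum\theta_i=1$. We have $l\ge2$, because $W$ is $O(p+1)$-invariant and $X_0\in W$.

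Let $\Pi'\subset\Pi$ be the orthogonal complement of the differences $Y_i-Y_j$. The points $X_0,\dots,X_l$ have the same norm and the same $\Pi'$-component. So they do not lie in $\Pi'$, and there are orthogonal maps $O_i$ that fix $\Pi'$ pointwise and send $X_0$ to $X_i$.

Near $X_0$ we use coordinates $(\xi,g)$. Here $g=\frac12(|X|^2-\varrho^2)$, and $\xi\in\partial B$ is obtained from $X$ by rescaling its component orthogonal to $\Pi'$. Locally $O_i^{-1}W=\{g<g_i(\xi)\}$, where $g_i$ and $\nabla g_i$ vanish at $X_0$. The mean curvature of such a domain at $X_0$ is $(n-\triangle g_i)/\varrho$. Hence $\triangle g_i(X_0)=n$.

Let $X=(\xi,g)\in\Omega$ be close to $X_0$, and put $X_i':=O_i(\xi,g_i(\xi))\in\partial W$. These points are close to the $X_i$ and have the same $\Pi'$-component as $X$. So $Y=\sum\theta_i'Y_i'$ is a convex combination, with $\theta_i'\to\theta_i$ as $X\to X_0$. By \eqref{eq_hull},
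\[ g<\textstyle\sum\theta_i'g_i(\xi)=\sum\theta_ig_i(\xi)+o(|\xi-X_0|^2). \]
Thus $\partial\Omega$ is tangent to $\partial B$ at $X_0$, and it is the graph of a function $g_0$ with $\triangle g_0(X_0)\le n$. So its mean curvature is non-negative.
\end{proof}

Next we show that $Z\cap W\cap\{r\ge\theta|X|\}$ is bounded for each $\theta>0$. In the coordinates $(Y,|X|^2)$, balls centered on $\Pi$ become subgraphs of affine functions. The set $E_\cyl$ becomes the subgraph of the uniformly convex function $(1+\frac pq)|x_2|^2+|y|^2$. The blow-downs of $W$ converge to $E_\cyl$ in the local Hausdorff sense, and smoothly near any regular point. So at large scales, their tangent planes near such a point correspond to balls in $W$. These balls cover a one-sided neighborhood of the boundary. Compact subsets of $E_\cyl$ are eventually covered as well. This proves the assertion.

We now apply the mirror versions of Corollary~\ref{Cor_onesided} and Lemma~\ref{Lem_slide} to $Z$ and the translates of $W$. A limit of $W-y_j$ with bounded neck scales is $G$-invariant, lies in $\cA$, and satisfies \eqref{eq_graphcrit} by \eqref{eq_const}. So it has smooth boundary, as Lemma~\ref{Lem_slide} requires. We conclude that $Z\cap W=\emptyset$.
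\end{proof}

\subsection{Removing the threshold}
In this subsection we assume \eqref{eq_dim} and apply the preceding results with $k+1$ in place of $k$. So $W\subset\R^{n+2}$ is $G$-invariant with $b(W)\ne0$, and $M=\partial W$ has dimension $n+1$.

On $M\cap\{r_1r_2>0\}$, the $x_i$-component of $\nu$ has the form $\mu_ix_i$. By Proposition~\ref{Prop_balls}, $M$ is touched at each such point by a ball of radius $1/\mu_1$ from inside and by a ball of radius $-1/\mu_2$ from outside. Hence
\begin{equation}\label{eq_pinch}
 \mu_2<0<\mu_1,\qquad\mu_2\le A\le\mu_1,\qquad\mu_1\ge\frac1{C_W(1+|X|)}.
\end{equation}
Define
\[ \varphi:=\begin{cases}(\mu_1-\mu_2)(r_1r_2)^{-3/2}&\text{if }p,q\ge6,\\ r_1^{-(p-1)/2}r_2^{-(q-1)/2}&\text{otherwise.}\end{cases} \]
Then $\varphi\to\infty$ along $\{r_1r_2=0\}$. Where $u_W$ is defined, $\varphi$ is comparable to $r^{-\beta}$.

\begin{Lemma}\label{Lem_super}
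With $T:=r_1^{-2}+r_2^{-2}$, we have $L\varphi\le-\delta T\varphi$ and $|\nabla\varphi|\le CT^{1/2}\varphi$. The constants depend only on $p,q,k$.
\end{Lemma}

\begin{proof}
Let $\alpha_i=\nabla\log r_i$ and $(p_1,p_2)=(p,q)$. Since $M$ is minimal,
\[ \triangle\log r_i=p_ir_i^{-2}-|\alpha_i|^2,\qquad|\alpha_i|^2=r_i^{-2}-\mu_i^2,\qquad\alpha_1\cdot\alpha_2=-\mu_1\mu_2. \]
Differentiating $\mu_ix_i$, and using $L\nu=0$ and $\triangle x_i=0$, we find
\[ \nabla\mu_i=(A-\mu_i)\alpha_i,\qquad L\mu_i=-2\alpha_i\cdot\nabla\mu_i. \]

Suppose that $p,q\ge6$. Put $\mu=\mu_1-\mu_2$ and $\Theta=(\mu_1-A)/\mu$, so that $0\le\Theta\le1$ by \eqref{eq_pinch}. Let $H:=\alpha_1\cdot\Theta\alpha_1+\alpha_2\cdot(1-\Theta)\alpha_2\le T$. Then
\[ \nabla\log\mu=-\Theta\alpha_1-(1-\Theta)\alpha_2,\qquad L\mu=2H\mu. \]
This gives the gradient bound. With $s=\frac32$ it also gives
\begin{align*}
 \frac{L\varphi}\varphi&=(2+2s)H+(s+s^2)|\alpha_1+\alpha_2|^2-s\Big(\frac p{r_1^2}+\frac q{r_2^2}\Big)\\
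 &\le\big((s+1)(s+2)-6s\big)T=-\tfrac14T.
\end{align*}

In the other case the gradient bound is clear. With $s_i=(p_i-1)/2>0$ we have
\[ -\frac{\triangle\varphi}\varphi=\sum_i\frac{s_i^2}{r_i^2}+\sum_is_i\mu_i^2+(s_1\mu_1+s_2\mu_2)^2\ge\delta T. \]
Since $\sum\mu_i^2r_i^2\le1$, the first sum is at least $(s_1\mu_1-s_2\mu_2)^2$. Therefore
\[ -\frac{\triangle\varphi}\varphi\ge\sum_i\frac{p_i(p_i-1)}2\mu_i^2\ge\sqrt{p(p-1)q(q-1)}\,|\mu_1\mu_2|. \]
On the other hand, $\tr\big((\mu_1-A)(A-\mu_2)\big)\ge0$ gives $|A|^2\le(n+1)|\mu_1\mu_2|$. The lemma now follows from \eqref{eq_dim}.
\end{proof}

\begin{Lemma}\label{Lem_speed}
Suppose that $|Q(W)|\le K_0$ and $b(W)=\eps e_{k+1}$ with $\eps>0$. Then the positive Jacobi field $v=|\nu\cdot e_{k+1}|$ satisfies
\[ v\le C\eps\,(1+r+\sigma_W(y))^\kappa\varphi, \]
where $C$ does not depend on $W$ or $\eps$.
\end{Lemma}

\begin{proof}
Let $u:=\partial_{k+1}u_W$, extended by zero, and $N(s):=s^{-\kappa}\sup_{M\cap B_s(y)}v/\varphi$. Where $u_W$ is defined, $u$ is comparable to $v$ and solves the linearized equation. So (H1) and (H3) hold for $s\ge C(1+\sigma_W(y))$, with the same proofs as before.

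We claim that (H2) holds at these scales with $K=0$. Let $y_0\in B_s(y)$ lie on the axis, let $\theta$ be small, and put $\psi(x,y'):=1+|y'-y_0|^2/(C_1\theta s)^2$. By Lemma~\ref{Lem_super}, $L(\varphi\psi)<0$ on $\{r\le\theta s\}$ for a large $C_1$ independent of $\theta$. We apply the maximum principle to $v/(\varphi\psi)$ on $\{r\le\theta s,\ |y'-y_0|\le s/2\}$. This quotient vanishes where $r_1r_2=0$. So at $y'=y_0$,
\[ \frac v\varphi\le\sup_{\{r=\theta s,\ |y'-y_0|\le s/2\}}\frac v\varphi+4C_1^2\theta^2\sup_{B_{2s}(y)}\frac v\varphi. \]
Fix $\theta$ with $4C_1^2\theta^2\le2^{-\kappa-4}$. Interior estimates on $\{r\ge\theta s\}$ now give (H2).

By \eqref{eq_pinch} and $v\le1$, we have $N=O(s^\gamma)$. So Corollary~\ref{Cor_leading} applies, and the leading mode is $\eps r^{-\gamma}$ by \eqref{eq_Qb}. Proposition~\ref{Prop_modes}(b) with $a=0$, $K=0$ and $S\to\infty$ gives $N(s)\le C\eps$ for all $s\ge C(1+\sigma_W(y))$.
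\end{proof}

\subsection{The foliation}
\begin{Proposition}\label{Prop_foliation}
Assume \eqref{eq_dim}. For every symmetric $Q$ there is a sliding family $(F_c)$ of centered minimizers with $Q(F_c)=Q$ that are invariant under translations by $\nul Q$.
\end{Proposition}

\begin{proof}
Extend $Q$ by zero to $\R^{k+1}$ and let $\eps_j\searrow0$. Let $W_j$ be the solution from Proposition~\ref{Prop_exist} for $(Q,\eps_je_{k+1})$. Then $\sigma_{W_j}(0)\le C$. Put $W_{j,c}:=W_j-(c/\eps_j)e_{k+1}$, so that $u_{W_{j,c}}-u_{W_j}=cr^{-\gamma}+o_0$.

Fix $s\ge1$, and suppose that $|c|,|c'|,\sigma_{W_j}(y)\le s$. By Lemmas~\ref{Lem_sep}(a) and \ref{Lem_uniform}(a), the neck scale of $W_{j,c}$ is at most $C(s)$ on $B_s(y)$. As $c$ varies, $\partial W_{j,c}$ moves with normal speed $v/\eps_j$. By Lemma~\ref{Lem_speed} and $|\mu_i|\le1/r_i$, this speed is at most $C(s,\eta)$ on $B_s(y)\cap\{r_1,r_2\ge\eta\}$. The area bounds for minimizers therefore give, for every $\eta>0$,
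\begin{equation}\label{eq_equi}
 \big|(W_{j,c}\triangle W_{j,c'})\cap B_s(y)\big|\le C(s)\eta+C(s,\eta)|c-c'|.
\end{equation}

So $W_{j,c}$ converges for all $c$ along one subsequence. A translation by $te_{k+1}$ changes $c$ only by $\eps_jt$. Hence \eqref{eq_equi} shows that the limits have the form $F_c\times\R$. By Corollary~\ref{Cor_limit} and \eqref{eq_const}, we have $F_c\in\cA$, $Q(F_c)=Q$ and $u_{F_c}-u_{F_0}=cr^{-\gamma}+o_0$. The sets $F_c$ inherit the symmetries of $W_j$, so they are tame.

Finally, for fixed $y\in\R^k$ we have $\limsup_j\sigma_{W_j}(y)\le C(1+\sigma_{F_0}(y))$. Indeed, Lemma~\ref{Lem_uniform}(a) for $W_j$ at the origin controls the scales above $C(1+|y|)$. The remaining scales form a compact range, on which we use the same lemma for $F_0$ and the convergence. So \eqref{eq_equi} gives the required equicontinuity.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_main}}
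Fix $Q$, and let $(F_c)$ be the family from Proposition~\ref{Prop_foliation}. By Proposition~\ref{Prop_unique}(b), we can shift the parameter so that $0\in\partial F_0$. For $P=y\cdot Qy+c$ we set $E_P:=F_c$. For $P=y\cdot Qy+b\cdot y$ with $0\ne b\in\nul Q$, let $E_P$ be the solution from Proposition~\ref{Prop_exist}, translated along $b$ so that $0\in\partial E_P$.

These definitions involve no choices. Indeed, by \eqref{eq_normal}, the graph functions of two centered minimizers with the same $(Q,b)$ differ by $cr^{-\gamma}+o_0$ for some $c$. So by Proposition~\ref{Prop_unique} the two minimizers belong to the same sliding family, and only one of its boundaries contains the origin. In particular, $E_0=E_\cyl$, and the definitions are equivariant under $O(k)$.

Every polynomial of degree at most two can be written as $P(\cdot-z)$ for a unique $P$ of one of these two forms. The vector $z$ is unique modulo $\nul Q\cap b^\perp$. We set $E_{P(\cdot-z)}:=E_P+z$. This is well defined and gives (b).

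For every $P$, the sets $E_{P+c}$ form a sliding family. This gives (d), as well as (c) for $a=0$. For $a=1$, assertion (c) follows from \eqref{eq_normal} and \eqref{eq_transl}. For $a=2$, it follows from \eqref{eq_Qb}.

It remains to prove (a). Let $E\in\cA$. If $b(E)\ne0$, then $E$ is a translate of some $E_P$ by Theorem~\ref{Thm_graphs}. If $b(E)=0$, then after a translation both $E$ and $F_0$ satisfy \eqref{eq_normal} with $b=0$. So $u_E-u_{F_0}=cr^{-\gamma}+o_0$ for some $c$, and $E=F_c$ by Proposition~\ref{Prop_unique}(a).

Finally, suppose that $E_P=E_{P'}+(x_0,0)$. Then $u_{E_P}-u_{E_{P'}}=x_0\cdot\nu+o_\gamma$ is $G$-invariant, so $x_0=0$. Now (c) gives $P=P'$. \qed

\end{document}
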